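\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\def\id{\mathrm{id}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\bG{\mathbb{G}}
\def\cO{\mathcal{O}}
\def\cB{\mathcal{B}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}

\begin{document}
\title[Rational curves and slope stability]{On rational curves and the slope stability of sheaves in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in characteristic $0$ the slope stability of a sheaf of rank $r$ on projective space is equivalent to the vanishing of one space of sections on one rational curve. The curve passes many times through a single point. Its degree is a polynomial in $r$, independent of the dimension and of the Chern classes.

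As an application we give a randomized algorithm that decides slope stability, polystability and semistability, and finds the Harder--Narasimhan type, in time polynomial in the size of a presentation of the sheaf. The dimension is part of the input. The algorithm also applies to Higgs sheaves and to sheaves on hypersurfaces.
\end{abstract}
\maketitle

The aim of this article is to decide efficiently whether a coherent sheaf on $\bP^N$, given by matrices of homogeneous polynomials, is slope stable. We allow the rank, the degrees of the polynomials and the dimension $N$ to grow simultaneously.

Stability is a condition on all subsheaves, which makes it hard to verify. The standard tool is Hoppe's criterion \cite{Hoppe}, which concerns sections of exterior powers. Kaid and Kasprowitz \cite{KK} turned it into an algorithm for the semistability of kernel bundles on $\bP^N$. Brenner and Steinbuch \cite{BS} gave an algorithm on curves that uses symmetric and exterior powers. The linear systems occurring in these algorithms have size exponential in the rank, and for stability Hoppe's condition is sufficient but not necessary. In the physics literature stability is also tested numerically \cite{ABKO}.

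For representations of acyclic quivers the corresponding problems can be solved in polynomial time \cite{Cheng,CK,Huszar,IOS}. However, the Kronecker module that \'Alvarez-C\'onsul and King \cite{AK} attach to a sheaf consists of sections of high twists, and its dimension is not polynomially bounded when $N$ varies. The restriction theorems \cite{MR,Flenner,BK} meet a similar obstacle, because a complete intersection curve of non-linear hypersurfaces has degree at least $2^{N-1}$.

We prove two results. The first (Theorem \ref{Criterion} in \S\ref{CriterionSection}) is a necessary and sufficient condition for the stability of a torsion free sheaf $E$ of rank $r\geq 2$. Take a general map $f\colon\bP^1\to\bP^N$ of degree $4r^9$ that sends $2r^5$ points $t_i$ to the same point $p$. Then $E$ is stable if and only if, for an explicit integer $a$, no non-zero map $E_p\otimes\cO(a)\to f^*E$ is a scalar at all the $t_i$.

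The second (Theorem \ref{Algorithm} in \S\ref{Application}) is a randomized polynomial time algorithm for stability, polystability, semistability and the Harder--Narasimhan type. To our knowledge these problems were not known to be solvable in polynomial time, with or without randomness, when $N$ is part of the input.

Our strategy is as follows. The theorem of Grauert and M\"ulich \cite{GM} was extended to rational curves of higher degree by Patel, Riedl and Tseng \cite{PRT}, see also \cite{LR}. It says that the pull-back of a semistable sheaf to a general rational curve is balanced up to an error that does not depend on the degree of the curve. This detects semistability, because a destabilizing subsheaf produces an imbalance proportional to the degree. A subsheaf of equal slope produces no imbalance at all, and this is the main difficulty.

To make such subsheaves visible we consider the sheaf $\Hom(E_p,E)$. If $E$ is semistable, it has a smallest subsheaf of the same slope whose fiber at $p$ contains the identity. This construction is borrowed from Tannakian duality \cite[\S 2]{DM}. The subsheaf is proper exactly if $E$ is not stable. We blow up $p$ and modify $\Hom(E_p,E)$ along the exceptional divisor, so that the subsheaf gains degree each time the curve passes through $p$. It then becomes the first step of a Harder--Narasimhan filtration (Proposition \ref{Modification}), and the theorem of Grauert and M\"ulich applies on the blow-up.

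The method has limits. It needs characteristic $0$, and we have not tried to optimize the exponents. We do not obtain a deterministic algorithm, and we do not treat Gieseker stability. For unbounded $N$ the first would derandomize symbolic determinant identity testing, and Gieseker semistability is coNP-hard.

The article is organized as follows. Section \ref{Recollection} recalls slope stability and describes the subsheaves of equal slope by a finite dimensional algebra. Section \ref{Ingredients} introduces the curves and the modification, and Section \ref{CriterionSection} deduces the criterion. Section \ref{Line} contains the computations needed on $\bP^1$, and Section \ref{Application} gives the algorithm. The two lower bounds are proved in an appendix.

\medskip
\noindent{\bf Notations:} All fields have characteristic $0$, and $N\geq 2$. We write $E_p$ for the fiber of a sheaf $E$ at a point $p$ and $E_\eta$ for its generic fiber. For a vector space $U$ we put $\Hom(U,E):=U^\vee\otimes E$. Stability always means slope stability unless stated otherwise.

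\section{Recollection on slope stability}\label{Recollection}

\subsection{Sheaves with operators}
In order to treat sheaves on $\bP^N$, sheaves on other varieties and Higgs sheaves at the same time, we use the following language.

A \emph{sheaf with operators} on a smooth projective variety is a torsion free coherent sheaf $E$ together with a finite, possibly empty, list of endomorphisms of the vector space $E_\eta$ over the function field. Morphisms have to commute with the operators. A subsheaf is \emph{admissible} if it is saturated and its generic fiber is preserved by the operators. Admissible subsheaves thus correspond to invariant subspaces of $E_\eta$.

Degrees are computed by intersecting $c_1$ with a fixed curve class, which on projective space is the class of a line. The slope is $\mu=\deg/\rk$. We define stability and semistability by testing admissible subsheaves.

Sums, intersections and saturations of invariant subsheaves are invariant. The usual proofs \cite[Chapter 1]{HL} therefore give the following facts on $\bP^N$ and on $\bP^1$.
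\begin{enumerate}
\item There is a unique Harder--Narasimhan filtration, and it commutes with extensions of the ground field. The vertices of the upper convex hull of the points $(\rk S,\deg S)$, for $S$ admissible, are attained by the steps of this filtration and by no other admissible subsheaves. We call the slopes of its factors the \emph{slopes of $E$}.
\item If $\mu_{\min}(E)>\mu_{\max}(E')$, then every morphism $E\to E'$ is zero.
\item If $E$ is semistable, then so is $E^{\oplus n}$. Over an algebraically closed field, $E$ then has a filtration by admissible subsheaves whose quotients are stable of slope $\mu(E)$.
\end{enumerate}

If $E$ is semistable of slope $\mu$, we call an admissible subsheaf $S\subset E$ \emph{tight} if $\deg S=\mu\rk S$. We call $E$ \emph{polystable} if $E_\eta$ is spanned by the generic fibers of stable tight subsheaves. Equivalently, the reflexive hull of $E$ is a direct sum of stable sheaves of slope $\mu$. Stability and polystability are always understood over an algebraic closure. By specialization of subsheaves, they are unaffected by further field extensions.

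\begin{example}\label{Finite}
Let $X$ be a geometrically integral variety with a finite surjective map $\pi\colon X\to\bP^N$, and let $E'$ be torsion free on $X$. On $E=\pi_*E'$ take as operators the multiplications by generators of the function field of $X$. The admissible subsheaves of $E$ are the direct images of the saturated subsheaves of $E'$. Since $\pi_*$ preserves Hilbert polynomials, the stability properties of $E$ are those of $E'$ with respect to $\pi^*\cO(1)$.

A Higgs field is included by adding to the operators its components with respect to a basis of rational $1$-forms.
\end{example}

\subsection{Tight subsheaves and modules}
In this subsection the ground field is algebraically closed and $E$ is a semistable sheaf with operators on $\bP^N$, of rank $r$ and slope $\mu$. Fix a filtration as in (3) and a closed point $p$ at which all of its quotients are locally free.

\begin{lemma}\label{Exact}
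Let $S\subset E^{\oplus n}$ be tight.
\begin{enumerate}
\item Near $p$ the sheaf $S$ is a subbundle.
\item For any morphism $\varphi\colon S\to E^{\oplus n'}$, the kernel and the saturation of the image are tight. Their fibers at $p$ are the kernel and the image of $\varphi_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (1) for tight subsheaves of any sheaf $G$ that has a filtration whose quotients are stable of slope $\mu$ and locally free at $p$. We use induction on the length of the filtration.

Let $Q=G/G'$ be the last quotient, $S'=S\cap G'$ and $I=S/S'\subset Q$. We have $\deg S'\leq\mu\rk S'$ and $\deg I\leq\mu\rk I$. As $S$ is tight, both are equalities. By induction $S'$ is a subbundle of $G'$ near $p$, and we are done if $I=0$.

Otherwise $I=Q$ outside a set of codimension $2$, because $Q$ is stable. Moreover $I$ is saturated in $G/S'$, which is locally free at $p$. So $I$ is reflexive at $p$, and $I\to Q$ is an isomorphism there. Hence $I$ is a direct summand of $G/S'$ near $p$.

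For (2), the same count of degrees shows that $\ker\varphi$ and the saturation $I'$ of $I=\varphi(S)$ are tight, and that $I=I'$ outside a set of codimension $2$. By (1), both $I=S/\ker\varphi$ and $I'$ are locally free at $p$, so they coincide near $p$. Since $I'$ is a subbundle there, $\varphi$ has constant rank near $p$.
\end{proof}

We note two consequences. Applying the lemma to $S\oplus S'\to E^{\oplus n}$, we see that an intersection of tight subsheaves is tight and that $(S\cap S')_p=S_p\cap S'_p$. In particular $S\subset S'$ if and only if $S_p\subset S'_p$. Similarly, let $b\colon E^{\oplus n}\to E^{\oplus n'}$ be a constant matrix and let $S'\subset E^{\oplus n'}$ be tight. Applying the lemma to $E^{\oplus n}\oplus S'\to E^{\oplus n'}$, we see that $b^{-1}(S')$ is tight, with fiber $b^{-1}(S'_p)$.

Put $U:=E_p$. The sheaf $\Hom(U,E)\cong E^{\oplus r}$ has fiber $\End(U)$ at $p$. By the first consequence there is a smallest tight subsheaf
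$$P\subset\Hom(U,E)\quad\text{such that}\quad \id\in P_p .$$
We write $A:=P_p\subset\End(U)$. The next statement is a variant of a standard step in Tannakian reconstruction \cite[\S 2]{DM}.

\begin{proposition}\label{Algebra}
The subspace $A$ is a subalgebra of $\End(U)$. The map $S\mapsto S_p$ is an isomorphism from the ordered set of tight subsheaves of $E$ to the ordered set of $A$-submodules of $U$. In particular:
\begin{enumerate}
\item If $E$ is stable then $A=\End(U)$. Otherwise $\dim A\leq r^2-r+1$.
\item $E$ is polystable if and only if $A$ is semisimple.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $b\in A$. The preimage of $P$ under $\varphi\mapsto\varphi\circ b$ is tight and its fiber contains $\id$. So it contains $P$, which means that $Ab\subset A$.

Let $S\subset E$ be tight. The preimage of $\Hom(S_p,S)$ under the restriction map $\Hom(U,E)\to\Hom(S_p,E)$ is tight and its fiber contains $\id$. So it contains $P$, which means that $AS_p\subset S_p$. Conversely, let $U'\subset U$ be a submodule. By Lemma \ref{Exact} the saturated image of $P\otimes U'\to E$ is tight, with fiber $AU'=U'$. This gives the isomorphism.

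Now (1) follows from Burnside's theorem and the fact that the stabilizer of a proper non-zero subspace of $U$ has codimension at least $r-1$ in $\End(U)$. For (2), stable tight subsheaves correspond to simple submodules. So $E$ is polystable if and only if the faithful module $U$ is semisimple, that is, if and only if $A$ is semisimple.
\end{proof}

\section{The geometric ingredients: rational curves and a modification}\label{Ingredients}

We need two results on the blow-up of a point. The first bounds the slopes of the pull-back of a semistable sheaf to a generic rational curve. The second computes the Harder--Narasimhan filtration of a modification of $\Hom(U,E)$.

\subsection{Rational curves through a point}
Let $k$ be algebraically closed. Let $\sigma\colon Y\to\bP^N$ be the blow-up of $p=(1:p_1:\dots:p_N)\in\bP^N(k)$, with exceptional divisor $D$, and let $H$ be the pull-back of the hyperplane class. As a toric variety,
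$$Y=\{(z_0,w,z_1,\dots,z_N)\mid (z_0,w)\neq0,\ (z_1,\dots,z_N)\neq0\}/\bG_m^2 .$$
Here $z_0$, $w$ and $z_j$ for $j\geq1$ are sections of $H$, $D$ and $H-D$, and $\sigma$ is given by $x_0=z_0$, $x_j=p_jz_0+wz_j$.

Let $d\geq1$ and $0\leq m\leq d$. A \emph{curve of type $(d,m)$} is a morphism $f\colon\bP^1\to Y$ given by binary forms $f_0,h,g_1,\dots,g_N$ of degrees $d,m,d-m,\dots,d-m$. It has degree $d$ on $H$ and degree $m$ on $D$. We also write $f$ for its composition with $\sigma$, which is
\begin{equation}\label{Curve}
f=(f_0:p_1f_0+hg_1:\dots:p_Nf_0+hg_N).
\end{equation}
The zeros of $h$ are mapped to $p$.

The tuples defining such curves form a dense open subset $B$ of a vector space. Denote by $F\colon B\times\bP^1\to Y$ the evaluation map. The \emph{generic curve} is the curve over $k(B)$ given by the generic point of $B$, or any base change of it. For $m=0$ this is the generic map $\bP^1\to\bP^N$ of degree $d$, and $p$ plays no role.

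On any curve of type $(d,m)$ the Euler sequence of $Y$ pulls back to
\begin{equation}\label{Euler}
0\to\cO^{\oplus2}\to\cO(d)\oplus\cO(m)\oplus\cO(d-m)^{\oplus N}\to f^*T_Y\to0 .
\end{equation}
The tangent space of $B$ is the space of sections of the middle term, which is globally generated. Hence $F$ is smooth. It follows that the generic curve avoids every closed subset of $Y$ of codimension at least $2$ that is defined over $k$. So torsion free sheaves on $Y$ pull back to vector bundles, and saturated subsheaves pull back to subbundles. Operators can be pulled back as well, since $F$ is dominant.

Without operators the following result is the theorem of Grauert and M\"ulich in the form of \cite{PRT}. We give the classical argument (compare \cite[\S 3.1]{HL}) in order to check that operators do no harm.

\begin{proposition}\label{GM}
Let $G$ be a sheaf with operators on $Y$ that is semistable with respect to the class of a curve of type $(d,m)$. Let $f$ be the generic curve of this type. Then consecutive slopes of $f^*G$ differ by at most $1$. In particular all slopes lie within $\rk G-1$ of $\mu(f^*G)$.
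\end{proposition}
\begin{proof}
Let $\cT$ be the restriction to $\bP^1_{k(B)}$ of the relative tangent bundle of $F$. The kernel of $H^0(\cO(n))\otimes\cO\to\cO(n)$ is $\cO(-1)^{\oplus n}$. So by \eqref{Euler} the kernel of $T_B\otimes\cO\to f^*T_Y$ is an extension of $\cO^{\oplus2}$ by copies of $\cO(-1)$. The bundle $\cT$ is an extension of $T_{\bP^1}$ by this kernel. Thus $H^1(\cT)=0$, that is, $\cT=\bigoplus\cO(c_j)$ with all $c_j\geq-1$.

Suppose that $S$ is a step of the Harder--Narasimhan filtration of $f^*G$ with $\mu_{\min}(S)>\mu_{\max}(f^*G/S)+1$. Local sections of $\cT$ are derivations over $\cO_Y$. They therefore act on $f^*G$ and commute with the operators. The induced map
$$\cT\otimes S\to f^*G/S$$
is $\cO$-linear and commutes with the operators. It vanishes, because
$$\mu_{\min}(\cT\otimes S)\geq\mu_{\min}(S)-1>\mu_{\max}(f^*G/S).$$

Put $L:=k(B\times\bP^1)$. We have shown that $S_\eta\subset G_\eta\otimes_{k(Y)}L$ is preserved by all derivations of $L$ over $k(Y)$. Choose a basis of $G_\eta$. The entries of the basis of $S_\eta$ in reduced echelon form are then killed by all these derivations.

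The extension $L/k(Y)$ is purely transcendental. Indeed, if $t$ is an affine coordinate on $\bP^1$, the equations $x_j/x_0-p_j=h(t)g_j(t)/f_0(t)$ can be solved for the constant terms of the $g_j$. As the characteristic is $0$, the entries therefore lie in $k(Y)$.

Thus $S=f^*S'$ for an admissible subsheaf $S'\subset G$. Since $\mu(S)>\mu(f^*G)$, this contradicts the semistability of $G$.
\end{proof}

\subsection{The modification along the identity}\label{ModSection}
Let $E$ be a semistable sheaf with operators on $\bP^N_k$, of rank $r$ and slope $\mu$. From now on the point $p$ is generic as well. This means that $p_1,\dots,p_N$ are independent variables and that we work over an algebraic closure $k'$ of $k(p_1,\dots,p_N)$. Then $p$ satisfies the assumption made before Lemma \ref{Exact}, so that $U$, $P$ and $A$ are defined.

The restriction of $\sigma^*\Hom(U,E)$ to $D$ is $\End(U)\otimes\cO_D$. We define
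$$\cM:=\ker\Big(\sigma^*\Hom(U,E)\to\big(\End(U)/k'\id\big)\otimes\cO_D\Big).$$
The sheaves $\Hom(U,E)$, $\sigma^*\Hom(U,E)$ and $\cM$ have the same generic fiber, so their admissible subsheaves correspond to each other. For admissible $S\subset\Hom(U,E)$ we denote the corresponding subsheaves by $S^\sigma\subset\sigma^*\Hom(U,E)$ and $S^\cM=S^\sigma\cap\cM$. We define numbers $\delta(S)$ and $\nu(S)$ by
$$\deg S=\mu\rk S-\delta(S),\qquad c_1(S^\sigma)=(\deg S)H+\nu(S)D .$$
The number $\delta(S)$ lies in $\frac1r\bZ_{\geq0}$ and vanishes exactly if $S$ is tight. The number $\nu(S)$ measures the singularity of $S$ at $p$. Because $p$ is generic, it can be bounded without reference to the Chern classes of $E$.

\begin{lemma}\label{Multiplicity}
If $S$ has rank $s$, then $\nu(S)\leq\delta(S)+s(r-1)$.
\end{lemma}
\begin{proof}
Let $l$ be the generic curve of type $(1,1)$ over $k'$. The coefficients of the linear forms in \eqref{Curve} are then algebraically independent over $k$. So, as a map to $\bP^N$, $l$ is also the generic curve of type $(1,0)$ over $k$. Proposition \ref{GM} gives $\mu_{\max}(l^*E)\leq\mu+r-1$.

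Now $l^*S^\sigma$ is an admissible subbundle of $(l^*E)^{\oplus r}$ of degree $\deg S+\nu(S)$. Hence $s\mu-\delta(S)+\nu(S)\leq s(\mu+r-1)$.
\end{proof}

\begin{proposition}\label{Modification}
Suppose that $m\geq1$ and $d>m(r^4+1)$, and put $\gamma:=d\mu-m$. With respect to the class of a curve of type $(d,m)$:
\begin{enumerate}
\item $P^\cM$ is semistable of slope $\gamma+m/\dim A$;
\item $\cM/P^\cM$ is zero or semistable of slope $\gamma$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $S\subset\Hom(U,E)$ be admissible of rank $s$. Put $\epsilon(S)=1$ if the fiber of $S^\sigma$ at the generic point of $D$ contains $\id$, and $\epsilon(S)=0$ otherwise. Then $c_1(S^\cM)=c_1(S^\sigma)-(s-\epsilon(S))D$. Therefore
$$e(S):=\deg S^\cM-s\gamma=-d\,\delta(S)+m\big(\nu(S)+\epsilon(S)\big).$$

Suppose that $S$ is not tight. Then $\delta(S)\geq1/r$. Since $s\leq r^2$ we have $s(r-1)+1\leq r^3$, so Lemma \ref{Multiplicity} gives
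$$e(S)\leq-(d-m)\delta(S)+mr^3\leq-\frac{d-m}{r}+mr^3<0 .$$

Suppose that $S$ is tight. Then $S$ is a subbundle near $p$ by Lemma \ref{Exact}, so $\nu(S)=0$. Moreover $\epsilon(S)=1$ if and only if $\id\in S_p$, that is, if and only if $P\subset S$.

We conclude that $e(S)=m$ if $S$ is tight and contains $P$, and that $e(S)\leq0$ in all other cases. The first case applies to $P$, which has rank $\dim A$, and to $\Hom(U,E)$. Both claims follow.
\end{proof}

\section{The stability criterion}\label{CriterionSection}

Let $E$ be a sheaf with operators on $\bP^N_k$, of rank $r\geq2$ and slope $\mu$. We fix the integers
\begin{equation}\label{Constants}
m:=2r^5,\qquad d:=4r^9,\qquad\gamma:=d\mu-m,\qquad a:=\gamma+2r^3+r^2 .
\end{equation}
They satisfy the assumption of Proposition \ref{Modification}.

A \emph{test curve} consists of a point $p\in\bP^N$, distinct points $t_1,\dots,t_m\in\bP^1$, and a morphism $f\colon\bP^1\to\bP^N$ of degree $d$ such that $f(t_i)=p$ for all $i$ and $E$ is locally free along the image of $f$. The fiber of $\Hom(E_p,f^*E)$ at each $t_i$ is $\End(E_p)$. We denote by
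$$M_f\subset\Hom(E_p,f^*E)$$
the subsheaf of those sections whose value at every $t_i$ is a multiple of the identity.

By \eqref{Curve} the test curves form an irreducible variety. Its generic point is given by the generic curve of type $(d,m)$ through the generic point $p$, together with the zeros of $h$. For this \emph{generic test curve} and semistable $E$ we have $M_f=f^*\cM$.

\begin{theorem}\label{Criterion}
Let $E$ be a torsion free sheaf of rank $r\geq2$, without operators, on $\bP^N$ over an algebraically closed field of characteristic $0$. With the notation \eqref{Constants} the following are equivalent:
\begin{enumerate}
\item $E$ is slope stable.
\item $H^0(\bP^1,M_f(-a))=0$ for a general test curve.
\item $H^0(\bP^1,M_f(-a))=0$ for some test curve.
\end{enumerate}
\end{theorem}
\begin{proof}
The $M_f$ form a family of vector bundles over the variety of test curves. By semicontinuity, each of (2) and (3) is equivalent to the vanishing for the generic test curve $f$. This vanishing means that $\mu_{\max}(M_f)<a$.

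If $E$ is stable, then $A=\End(U)$ by Proposition \ref{Algebra}. So $\cM=P^\cM$ is semistable of slope $\gamma+m/r^2=\gamma+2r^3$. Proposition \ref{GM} gives
$$\mu_{\max}(M_f)\leq\gamma+2r^3+r^2-1<a .$$

If $E$ is semistable but not stable, then $\dim A\leq r^2-r+1$. For $r\geq2$ we have $2r(r-1)\geq r^2-r+1$, and so
$$\frac{m}{\dim A}-\frac{m}{r^2}\geq\frac{m(r-1)}{r^2(r^2-r+1)}\geq\frac{m}{2r^3}=r^2 .$$
Thus $f^*P^\cM\subset M_f$ has slope at least $a$.

If $E$ is not semistable, it has a saturated subsheaf $S$ of slope at least $\mu+1/r^2$. Then $M_f$ contains $\Hom(E_p,f^*S)(-t_1-\dots-t_m)$, whose slope is at least $\gamma+d/r^2\geq a$.
\end{proof}

The same arguments give more precise information, which we now record for sheaves with operators.

\begin{proposition}\label{Recover}
Let $E$ be a sheaf with operators of rank $r$ on $\bP^N$.
\begin{enumerate}
\item Let $f\colon\bP^1\to\bP^N$ be the generic map of degree $d_0\geq r^3$. The proper non-zero steps of the Harder--Narasimhan filtration of $E$ pull back to exactly those steps of the filtration of $f^*E$ at which the slope drops by more than $1$.
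\item Let $E$ be semistable with $r\geq2$, and let $f$ be the generic test curve. Let $S\subset M_f$ be the step of the Harder--Narasimhan filtration formed by the slopes larger than $\gamma+r^2$. Then $A$ is the fiber at $t_1$ of the saturation of $S$ in $\Hom(U,f^*E)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $r_i$ and $\mu_i$ be the ranks and slopes of the factors of $E$. By Proposition \ref{GM}, the slopes of the pull-back of the $i$-th factor lie within $r_i-1$ of $d_0\mu_i$, and consecutive ones differ by at most $1$. Since $\mu_i-\mu_{i+1}\geq1/r^2$, the slopes belonging to consecutive factors are separated by at least $d_0/r^2-(r-2)\geq2$. So the filtrations of the pulled back factors combine to the Harder--Narasimhan filtration of $f^*E$, and the claim follows.

(2) By Propositions \ref{GM} and \ref{Modification}, the slopes of $f^*P^\cM$ are at least $\gamma+2r^3-(r^2-1)>\gamma+r^2$. Those of $f^*(\cM/P^\cM)$ are less than $\gamma+r^2$. Hence $S=f^*P^\cM$. Its saturation is $f^*P$, whose fiber at $t_1$ is $P_p=A$.
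\end{proof}

\section{Computations on the projective line}\label{Line}

We call a procedure \emph{algebraic} if it handles field elements only by arithmetic operations and tests for zero. We call it \emph{polynomial} if the number of these operations is polynomial in the ranks, the degrees and the number of data involved, and if over $\bQ$ it runs in polynomial time. Solving a linear system is such a procedure.

A bundle on $\bP^1$ will be given as a sum of line bundles, and a morphism as a matrix of binary forms. Degrees are always counted in unary.

\begin{lemma}\label{Kernel}
Let $\psi\colon G\to G'$ be a morphism of bundles on $\bP^1$. Let $t_1,\dots,t_m$ be distinct rational points and let $W_i\subset G_{t_i}$ be subspaces. Denote by $K\subset\ker\psi$ the subsheaf of sections whose value at $t_i$ lies in $W_i$ for all $i$. There is a polynomial algebraic procedure that computes a splitting of $K$ and the matrix of $K\to G$.
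\end{lemma}
\begin{proof}
The degrees of the summands of $K$ are bounded above by the largest degree in $G$. Also $\deg K\geq\deg G-\deg\psi(G)-m\rk G$, and $\deg\psi(G)$ is bounded above in terms of $G'$. So the free graded module $\bigoplus_jH^0(K(j))$ has its generators in an explicit range of degrees of polynomial size.

For each $j$ in this range, $H^0(K(j))$ is the solution space of a linear system read off from the input. Choose a basis of a complement of $H^0(\cO(1))\cdot H^0(K(j-1))$ in it. Together these elements form a basis of the module.
\end{proof}

Without operators, a splitting already determines the Harder--Narasimhan filtration. A reader interested only in this case can pass to the next section. In the presence of operators we use the following theorem of Ivanyos, Qiao and Subrahmanyam.

\begin{proposition}[{\cite[Theorem 1.5]{IQS}}]\label{IQS}
There is a polynomial algebraic procedure that, given a basis of a linear space $\cB$ of square matrices, finds a subspace $Z$ for which $\dim Z-\dim\cB Z$ is maximal.
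\end{proposition}

Adding zero rows or columns, we may allow rectangular matrices $\cB\subset\Hom(V,W)$. As in \cite{CK,Huszar} we may also allow weights $u,w\in\bZ_{>0}$, given in unary, and maximize
\begin{equation}\label{Weighted}
u\dim V'-w\dim\cB V'
\end{equation}
over all subspaces $V'\subset V$. For this, apply the proposition to $\cB\otimes\Hom(k^u,k^w)$. If $V'$ is the span of the components of $Z\subset V\otimes k^u$, then $Z\subset V'\otimes k^u$ and the image of $Z$ is $\cB V'\otimes k^w$. So a maximizing $Z$ yields a maximizing $V'$.

The next proof is an effective version, on $\bP^1$, of the passage to Kronecker modules in \cite{AK}.

\begin{proposition}\label{HNLine}
Let $G$ be a bundle on $\bP^1$ with operators given by morphisms $\theta_j\colon G\to G(\ell)$, where $\ell\geq0$. There is a polynomial algebraic procedure that computes the Harder--Narasimhan filtration $(G_i)$ of $G$.
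\end{proposition}
\begin{proof}
Let $\rho=\rk G$. After twisting we may assume that the degrees of the summands of $G$ lie in an interval $[0,b]$. Then so do the slopes $\mu_i$ of $G$. Put
$$c:=\rho b+1,\qquad q:=2\rho^2,\qquad n:=2q\rho(b+c)(b+c+\rho\ell)+1,$$
and let $V:=H^0(G(c-1))$.

Distinct slopes differ by at least $2/q$. So for each proper non-zero step $G_i$ there is $\lambda\in\frac1q\bZ\cap[0,b]$ with $\mu_i>\lambda>\mu_{i+1}$. We first show how to find $G_i$ from such a $\lambda$.

For an admissible subbundle $S$ of rank $s$ put
$$v(S):=h^0(S(c-1))-(\lambda+c)s\in\tfrac1q\bZ .$$
We have $v(S)\geq\deg S-\lambda s$, with equality if all summands of $S$ have degree at least $-c$. If some summand has smaller degree, then $h^0(S(c-1))\leq(s-1)(b+c)<sc$, so that $v(S)<0$. The function $\deg S-\lambda s$ has a positive maximum, which is attained only at $G_i$. Therefore
\begin{equation}\label{Margin}
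v(S)\leq v(G_i)-\tfrac1q\qquad\text{for all admissible }S\neq G_i .
\end{equation}

Let $\cB\subset\Hom(G,G(n))$ be spanned by the products of a word of length $j\leq\rho$ in the operators with a form of degree $n-j\ell$. The empty word is allowed. A basis of $\cB$ is found by increasing the length one step at a time and keeping only linearly independent words. We let $\cB$ act on $V$.

For $V'\subset V$ let $S(V')$ be the smallest admissible subbundle whose twist by $\cO(c-1)$ contains the sections in $V'$, and let $s$ be its rank. Its generic fiber is spanned by the images of $V'$ under the words of length at most $\rho$. Multiplying $s$ independent such images by forms gives the first inequality in
$$s(n-\rho\ell)\leq\dim\cB V'\leq h^0\big(S(V')(c-1+n)\big)\leq s(n+b+c).$$
Consider the function
$$\Phi(V'):=\dim V'-\frac{\lambda+c}{n}\dim\cB V' .$$
By these inequalities and the choice of $n$ we have
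$$\Phi(V')<v(S(V'))+\tfrac1{2q},\qquad\Phi\big(H^0(G_i(c-1))\big)>v(G_i)-\tfrac1{2q}.$$
So by \eqref{Margin}, every $V'$ maximizing $\Phi$ satisfies $S(V')=G_i$. Such a $V'$ can be found, because $qn\Phi$ is of the form \eqref{Weighted}. The subbundle $S(V')$ is the double annihilator of $\cB V'$, and Lemma \ref{Kernel} computes it.

Finally, we carry this out for every $\lambda\in\frac1q\bZ\cap[0,b]$ and add $0$ and $G$ to the results. We obtain a list of admissible subbundles that contains all the $G_i$. They are the members of the list at the vertices of the upper convex hull of the points $(\rk,\deg)$.
\end{proof}

\section{Application: deciding stability in polynomial time}\label{Application}

We first fix the form of the input. It consists of a complex
$$F_{-1}\to F_0\to F_1$$
of sums of line bundles on $\bP^N_\bQ$, and of a possibly empty list of maps $\theta_j\colon F_0\to F_0(\ell)$ that preserve the kernel and the image at the generic point. The sheaf $E$ is the cohomology of the complex at $F_0$ modulo torsion, with operators $\theta_j/x_0^\ell$. This covers arbitrary presentations, syzygy sheaves and monads.

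The matrix entries may be given as lists of monomials with integer coefficients. More generally they may be given by arithmetic circuits with integer constants and gates $+,-,\times$. The formal degree of a circuit is obtained by giving degree $1$ to all leaves, adding degrees at products and taking the maximum at sums. The \emph{size} of the input is the length of its description, where $N$, $\ell$, the twists and the formal degrees are written in unary. With this convention the matrices can be pulled back along a map $\bP^1\to\bP^N$ in polynomial time.

\begin{theorem}\label{Algorithm}
There is a randomized algorithm whose running time is bounded by a polynomial in the size of the input, independent of $N$, and which does the following with probability at least $2/3$.
\begin{enumerate}
\item It finds the ranks and degrees of the factors of the Harder--Narasimhan filtration of $E$ with respect to the slope.
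\item It decides whether $E$ is slope semistable, whether it is slope polystable, and whether it is slope stable over $\overline{\bQ}$.
\end{enumerate}
\end{theorem}
\begin{proof}
We describe an algebraic procedure that takes the coefficients of two curves as additional input. We show that it is correct if these coefficients are independent variables, and then replace them by random integers.

\subsubsection*{The pull-back}
Let $f$ be one of the generic curves of Proposition \ref{Recover}. The kernel of $F_0\to F_1$ and the saturated image of $F_{-1}$ are subbundles of $F_0$ along $f$. Their pull-backs agree at the generic point of $\bP^1$ with the kernel and the image of the pulled back matrices. Thus
$$K:=\ker(f^*F_0\to f^*F_1),\qquad f^*E=\ker\big(K^\vee\to f^*F_{-1}^\vee\big)^\vee .$$
Lemma \ref{Kernel} gives splittings of both bundles and the projection $K\to f^*E$. The matrices of the operators on $f^*E$ are found by solving linear systems.

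\subsubsection*{The first curve}
Take $f$ of degree $(\rk F_0)^3$ and compute the Harder--Narasimhan filtration of $f^*E$ by Proposition \ref{HNLine}. By Proposition \ref{Recover}(1) this gives the ranks and degrees of the factors of $E$. In particular we know $r$ and $\mu$. If $r\leq1$ or if $E$ is not semistable, we are done.

\subsubsection*{The second curve}
Otherwise define $m$ and $d$ by \eqref{Constants}, and take $f$ as in \eqref{Curve} with $h=\prod_{i=1}^m(t-t_i)$. The parameters are the $p_j$, the $t_i$ and the coefficients of $f_0$ and of the $g_j$. This is the generic test curve.

The space $U=E_p$ is the cohomology of the complex evaluated at $p$, where we trivialize $\cO(1)$ by $x_0$. The projection $K\to f^*E$ identifies $U$ with the fiber of $f^*E$ at each $t_i$. So Lemma \ref{Kernel} computes $M_f$. After multiplication by $h$ the operators become morphisms $M_f\to M_f(d\ell+m)$, and this does not change the admissible subsheaves.

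We compute the Harder--Narasimhan filtration of $M_f$ and obtain $A\subset\End(U)$ from Proposition \ref{Recover}(2). By Proposition \ref{Algebra}, $E$ is stable if and only if $\dim A=r^2$, and $E$ is polystable if and only if $A$ is semisimple. In characteristic $0$ the radical of $A$ is the kernel of the form $(x,y)\mapsto\tr_U(xy)$. So semisimplicity is tested by one more rank computation.

\subsubsection*{Random parameters}
On independent variables the whole procedure performs at most $T$ operations, where $T$ is bounded by a fixed polynomial in the size of the input. Each quantity computed is a fraction of two polynomials in the variables. An operation at most doubles the maximal degree, so these polynomials have degree at most $2^T$.

Now choose the parameters uniformly and independently from $\{1,\dots,6T\cdot2^T\}$. By the Schwartz--Zippel lemma, with probability at least $2/3$ none of the at most $2T$ non-zero numerators and denominators vanishes. In this case every test for zero has the same outcome as for independent variables, and so the output is the same.

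The parameters have $O(T)$ digits. The procedure consists of a bounded number of stages, each of which runs in polynomial time over $\bQ$. So such a run takes polynomial time. Any other run is stopped, with an arbitrary answer, as soon as it meets an undefined step or exceeds this time bound.
\end{proof}

\begin{remark}
Without operators the algorithm uses nothing but Gaussian elimination. Suppose moreover that the complex is known to be a monad, so that $E$ is a vector bundle of known rank and degree. Then Theorem \ref{Criterion} gives a test whose answer ``stable'' is never wrong. A test curve with $H^0(M_f(-a))=0$ is a proof of stability that can be checked deterministically. By the last step of the above proof, every stable $E$ has such a proof of polynomial size.
\end{remark}

\begin{example}[Hypersurfaces]
Let $X\subset\bP^{N+1}$ be a geometrically integral hypersurface of degree $n$, whose equation has integer coefficients and is monic in $x_{N+1}$. Let $E'$ be given as above by a complex of sums of sheaves $\cO_X(j)$.

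For the projection $\pi\colon X\to\bP^N$ we have $\pi_*\cO_X=\bigoplus_{i=0}^{n-1}\cO(-i)$, and $x_{N+1}$ acts by the companion matrix of the equation. Expand the matrix entries in powers of $x_{N+1}$ and substitute the companion matrix. This gives circuits of polynomial size and formal degree for a complex defining $\pi_*E'$, on which $x_{N+1}$ is an operator.

By Example \ref{Finite}, Theorem \ref{Algorithm} decides the stability properties of $E'$ in time polynomial in the dimension and the degree of $X$ and in the size of the data. If $X$ is smooth and $E'$ is locally free, then $E'$ admits a Hermite--Einstein metric for the Fubini--Study form if and only if it is polystable \cite{UY}. So the existence of such a metric is decided as well.
\end{example}

\section{Appendix: two lower bounds}

We include two simple observations that explain the shape of Theorem \ref{Algorithm}. Neither of them needs operators.

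\begin{proposition}
For inputs as in Section \ref{Application}:
\begin{enumerate}
\item A deterministic polynomial time test for slope semistability would give a deterministic polynomial time test for the vanishing of the determinant of a matrix of linear forms.
\item Deciding Gieseker semistability is coNP-hard, already in rank $2$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $\psi\colon\cO^{\oplus n}\to\cO(1)^{\oplus n}$ be a matrix of linear forms. Its kernel is zero or has slope at most $0$. So $\cO(1)\oplus\ker\psi$ is slope semistable if and only if $\det\psi\neq0$.

(2) Given integers $c_1,\dots,c_N$, let $Z\subset\bP^N$ be the finite scheme defined by the forms $x_j^2-x_0^2$ and $\sum_jc_jx_j$. It is non-empty if and only if $\sum_j\pm c_j=0$ for some choice of signs. This is the partition problem, which is NP-complete.

The ideal sheaf $I_Z$ is the cokernel of the matrix of Koszul relations modulo torsion, so $\cO\oplus I_Z$ has a description of polynomial size. This sheaf is Gieseker semistable if and only if $Z$ is empty.
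\end{proof}

No deterministic polynomial time test for the problem in (1) is known, and by \cite{KI} such a test would imply new circuit lower bounds.

\begin{thebibliography}{99}
\bibitem{AK} L. \'Alvarez-C\'onsul and A. King, \emph{A functorial construction of moduli of sheaves}, Invent. Math. 168 (2007).
\bibitem{ABKO} L. B. Anderson, V. Braun, R. L. Karp and B. A. Ovrut, \emph{Numerical Hermitian Yang--Mills connections and vector bundle stability in heterotic theories}, arXiv:1004.4399.
\bibitem{BK} V. Balaji and J. Koll\'ar, \emph{Restrictions of stable bundles}, Contemp. Math. 564 (2012).
\bibitem{BS} H. Brenner and J. Steinbuch, \emph{Deciding stability of sheaves on curves}, arXiv:2103.12493.
\bibitem{Cheng} C.-Y. Cheng, \emph{A deterministic algorithm for Harder--Narasimhan filtrations for representations of acyclic quivers}, arXiv:2111.06428.
\bibitem{CK} C. Chindris and D. Kline, \emph{Simultaneous robust subspace recovery and semi-stability of quiver representations}, arXiv:2003.02962.
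\bibitem{DM} P. Deligne and J. S. Milne, \emph{Tannakian categories}, in: Lecture Notes in Math. 900, Springer, 1982.
\bibitem{Flenner} H. Flenner, \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. 59 (1984).
\bibitem{GM} H. Grauert and G. M\"ulich, \emph{Vektorb\"undel vom Rang 2 \"uber dem $n$-dimensionalen komplex-projektiven Raum}, Manuscripta Math. 16 (1975).
\bibitem{Hoppe} H. J. Hoppe, \emph{Generischer Spaltungstyp und zweite Chernklasse stabiler Vektorraumb\"undel vom Rang 4 auf $\bP_4$}, Math. Z. 187 (1984).
\bibitem{Huszar} A. Huszar, \emph{Non-commutative rank and semi-stability of quiver representations}, arXiv:2111.00039.
\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.
\bibitem{IQS} G. Ivanyos, Y. Qiao and K. V. Subrahmanyam, \emph{Constructive non-commutative rank computation is in deterministic polynomial time}, Comput. Complexity 27 (2018).
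\bibitem{IOS} Y. Iwamasa, T. Oki and T. Soma, \emph{Algorithmic aspects of semistability of quiver representations}, arXiv:2407.06493.
\bibitem{KI} V. Kabanets and R. Impagliazzo, \emph{Derandomizing polynomial identity tests means proving circuit lower bounds}, Comput. Complexity 13 (2004).
\bibitem{KK} A. Kaid and R. Kasprowitz, \emph{Semistable vector bundles and Tannaka duality from a computational point of view}, Exp. Math. 21 (2012), 171--188.
\bibitem{LR} B. Lehmann and E. Riedl, \emph{Restricted tangent bundles for general free rational curves}, Int. Math. Res. Not. (2023).
\bibitem{MR} V. B. Mehta and A. Ramanathan, \emph{Restriction of stable sheaves and representations of the fundamental group}, Invent. Math. 77 (1984).
\bibitem{PRT} A. Patel, E. Riedl and D. Tseng, \emph{Moduli of linear slices of high degree hypersurfaces}, arXiv preprint, 2020.
\bibitem{UY} K. Uhlenbeck and S.-T. Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986).
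\end{thebibliography}

\end{document}
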